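\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\ut}{{\underline t}}
\newcommand{\us}{{\underline s}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\SF}{\mathcal F}
\newcommand{\SC}{\mathcal C}
\newcommand{\SM}{\mathcal M}

\title{Attractors and Time Averages\\ for Generic Families under Singular Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit an open and dense set of smooth one-parameter families of
diffeomorphisms of a compact manifold, of any dimension, with the
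following property. If the parameter is drawn independently at each step
from any law of positive Hausdorff dimension, then almost every orbit of
every point has time averages, given by finitely many absolutely
continuous physical measures. Up to a period, equilibrium is approached
exponentially fast in total variation. In fact these conclusions hold if,
and only if, some Cartesian power of the law has positive dimension.
For Frostman laws, such as the Cantor measure, the physical measures have
$C^\infty$ densities. Families with several parameters are also treated.

\smallskip\noindent
Key-words: random perturbations, singular noise, physical probabilities,
sum-product estimates.

\begin{center}{\bf R\'esum\'e}\end{center}
Pour un ouvert dense de familles \`a un param\`etre de diff\'eomorphismes
d'une vari\'et\'e compacte, tout bruit de dimension de Hausdorff
strictement positive produit un nombre fini de mesures physiques
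absolument continues. Elles d\'ecrivent presque toute orbite de chaque point.
\end{abstract}

\tableofcontents

\section{Introduction}

A diffeomorphism may have infinitely many sinks, and Newhouse~\cite{N}
found open sets of surface diffeomorphisms where this is the generic
situation. Palis~\cite{Pa} nevertheless conjectured that every system can
be approximated by others with finitely many attractors, carrying physical
measures that are stable under noise.

Ara\'ujo~\cite[Theorem 1]{A1} showed that noise itself restores
finiteness. He composes maps of a parameterized family, with parameters
drawn uniformly from a ball, and makes two assumptions on the position
reached from an arbitrary point after sufficiently many steps:
\begin{enumerate}
\item[A)] the possible positions fill a ball of fixed radius around the
unperturbed one;
\item[B)] the law of the position is absolutely continuous.
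\end{enumerate}
He concludes that finitely many absolutely continuous physical measures
describe almost every orbit of every point. To secure A) and B) on a
general manifold he uses many parameters. With a single parameter he
verifies them for orbits that recur near a homoclinic tangency, in
dimension two~\cite[Theorem 2]{A1} and three~\cite{A2}.

Brin and Kifer~\cite{BK} had earlier treated chains with continuous
transition densities. Regularity and mixing under absolutely continuous
noise were studied in~\cite{ZH,AA}. Barrientos, Nakamura, Nakano and
Toyokawa~\cite{BNNT} removed hypothesis A), obtained exponential decay of
correlations, and characterized finiteness by an abstract property of the
transfer operator, mean constrictivity. When the parameters have a
density, B) may be replaced by a rank condition from control theory; see
Meyn--Tweedie~\cite[Chapter 7]{MT}, and Yarmola~\cite{Y} for generic
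degenerate perturbations of certain Anosov maps. In all these sufficient
conditions a density is present from the start, either in the transitions
or in the parameters.

Results that allow singular noise rely instead on special features of the
dynamics. Examples are Malicet's finiteness theorem on the
circle~\cite{Ma}, and the theorems of Brown--Lee--Obata--Ruan~\cite{BLOR}
and B\'enard--Zhang~\cite{BZ}, which require expansion conditions and
closeness to a volume preserving random walk. The latter do not cover
small perturbations of a map with sinks.

\medskip

In this paper we assume neither A) nor B), no density for the noise, and
nothing about the dynamics. We prove (Theorem~\ref{T1}) that {\em for an
open and dense set of one-parameter families, in every dimension, all the
conclusions of Ara\'ujo's theorem hold under every noise of positive
Hausdorff dimension, with exponential convergence in total variation}.
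The set of families is explicit and is the same for all noises. We also
determine exactly which noises give these conclusions. Moreover
(Theorem~\ref{T2}), {\em a Frostman noise of arbitrarily small exponent
produces physical measures with $C^\infty$ densities}.

These theorems concern generic $C^\infty$ families, whereas \cite{A1} and
\cite{BNNT} allow less regular ones once B) is granted.
Example~\ref{rot} shows that with singular noise some condition on the
family beyond A) and B) is unavoidable. For noise with a density,
Theorem~\ref{T1} could be obtained from the control-theoretic approach and
the transversality argument of section~\ref{families}. The main new point
is that a singular noise creates a density.

\medskip

The deep external input is Bourgain's theorem on the Fourier decay of
multiplicative convolutions~\cite{Bo}, in the form due to Orponen, de
Saxc\'e and Shmerkin~\cite{OSS}. Reducing a nonlinear problem to that
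theorem by Cauchy--Schwarz and linearization is an idea we know from
Bourgain--Dyatlov~\cite{BD}. Gaining derivatives from Lie brackets goes
back to H\"ormander~\cite{Ho} and, for averages against smooth measures,
to Christ--Nagel--Stein--Wainger~\cite{CNSW}. The closest results for
singular measures that we know are those of de Saxc\'e~\cite{Sa}, on
products of sets of positive dimension in simple Lie groups, and of
Li--Pham--Pham--Shen~\cite{LPPS}, on absolute continuity of scalar analytic
images of products of Frostman measures whose mean exponent exceeds $1/2$.

Section~\ref{notation} contains the definitions, the statements and some
examples. Section~\ref{tour} outlines the proof, which occupies
sections~\ref{families} to~\ref{averages}. Open questions are collected in
section~\ref{questions}.

\section{Notations, Definitions and the Main Theorems}\label{notation}

Let $M$ be a compact boundaryless $C^\infty$ Riemannian manifold of
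dimension $d\ge1$, with normalized volume $m$. Let $T=[0,1]^p$, $p\ge1$.
A {\em family} is a $C^\infty$ map $f:M\times T\to M$ such that each
$f_t=f(\cdot,t)$ is a diffeomorphism. Families are given the $C^\infty$
topology.

\subsection{Noises}

A {\em noise} is a Borel probability $\nu$ on $T$. We write $\nu^n$ for
the product measure on $T^n=[0,1]^{pn}$ and $\nu^\infty$ for the one on
$\Delta=(\supp\nu)^\N$. For $\ut=(t_1,t_2,\dots)$ we set
$f^n_\ut=f_{t_n}\circ\dots\circ f_{t_1}$.

\begin{definition}
A noise $\nu$ is {\em thick} if, for some $N\ge1$, the measure $\nu^N$ is
not carried by a Borel set of Hausdorff dimension zero. It is of
{\em product type} if $\nu\ll\nu_1\times\dots\times\nu_p$ for some
probabilities $\nu_1,\dots,\nu_p$ on $[0,1]$.
\end{definition}

When $p=1$ every noise is of product type. For any $p$, absolutely
continuous noises are thick and of product type. A probability on $[0,1]$
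is {\em Frostman} if, for some $C,\alpha>0$, it gives mass at most
$C|J|^\alpha$ to each interval $J$.

\subsection{Stationary and Physical Probabilities}

Let $P^n(x,\cdot)$ be the law of $f^n_\ut(x)$ and let
$Pu=\int u\circ f_t\,d\nu(t)$. A probability $\mu$ on $M$ is
{\em stationary} if it equals $\mu P=\int P(x,\cdot)\,d\mu(x)$. It is
{\em ergodic} if it is extremal among stationary probabilities or,
equivalently, if $\mu\times\nu^\infty$ is ergodic for the associated skew
product. Distinct ergodic stationary probabilities are mutually singular;
see~\cite{Ki} for these facts.

The {\em basin} of $\mu$ is the set of $x\in M$ such that, for
$\nu^\infty$-a.e.\ $\ut$,
\begin{equation}\label{birk}
\lim_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\varphi(f^j_\ut(x))
=\int\varphi\,d\mu\qquad\text{for all }\varphi\in C^0(M).
\end{equation}
An ergodic stationary probability is {\em physical} if its basin has
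positive volume.

\subsection{Nondegenerate Families}

Let $J_x$ be the space of $1$-jets at $x$ of vector fields. In a chart,
the $1$-jet of $X$ is $j^1_xX=(X(x),DX(x))$, so that
\[
\dim J_x=D:=d+d^2 .
\]
We fix a smooth Euclidean structure on this bundle. Writing $\partial_a$
for the derivative in the $a$th coordinate of $T$, consider the vector
fields
\[
Y^a_t(x)=(D_xf_t)^{-1}\,\partial_af_t(x),\qquad 1\le a\le p .
\]

\begin{definition}
The family $f$ is {\em nondegenerate} if, for all $(x,t)\in M\times T$ and
all $a$, the jets $j^1_x(\partial_a^iY^a_t)$, $i\ge0$, span $J_x$.
\end{definition}

For $p=1$ this says that none of the curves $t\mapsto j^1_xY_t$ has a
contact of infinite order with a linear hyperplane.

\subsection{Statement of the Results}

\begin{maintheorem}\label{T1}
For every $M$ and every $p\ge1$ the nondegenerate families form an open and
dense set. Let $f$ be nondegenerate and let $\nu$ be a noise of product
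type (an arbitrary noise, if $p=1$). Then $\nu$ is thick if, and only if,
there are finitely many probabilities $\mu_1,\dots,\mu_l$ on $M$ such that:
\begin{enumerate}
\item the $\mu_i$ are physical and absolutely continuous, and every
stationary probability is a convex combination of them;
\item their supports are pairwise disjoint and have nonempty interior;
\item each $x\in M$ determines pairwise disjoint open sets
$V_1(x),\dots,V_l(x)\subset\Delta$ for which
\begin{enumerate}
\item $\nu^\infty(V_1(x)\cup\dots\cup V_l(x))=1$;
\item \eqref{birk} holds with $\mu=\mu_i$ for $\nu^\infty$-a.e.\
$\ut\in V_i(x)$;
\item $\nu^\infty(V_i(x)\bigtriangleup V_i(y))\to0$ as $y\to x$;
\end{enumerate}
\item there are $n_*\ge1$ and $C>0$ such that, for all $x\in M$ and $n\ge1$,
\[
\Big\|\frac1{n_*}\sum_{j=n}^{n+n_*-1}P^j(x,\cdot)
-\sum_{i=1}^l\nu^\infty(V_i(x))\,\mu_i\Big\|_{TV}\le Ce^{-n/C}.
\]
\end{enumerate}
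\end{maintheorem}

\begin{maintheorem}\label{T2}
Let $f$ be nondegenerate and let $\nu\le C\,\nu_1\times\dots\times\nu_p$,
where the $\nu_a$ are Frostman. For every $k$ there is $n$ such that
$P^n(x,dy)=G(x,y)\,dm(y)$ with $G\in C^k(M\times M)$. The densities of
$\mu_1,\dots,\mu_l$ and the functions $x\mapsto\nu^\infty(V_i(x))$ are of
class $C^\infty$.
\end{maintheorem}

\begin{example}
Every $C^\infty$ diffeomorphism $g$ belongs to a nondegenerate
one-parameter family. Indeed, if $f$ is nondegenerate then so is
$g\circ f_{1/2}^{-1}\circ f_t$, which has the same fields $Y_t$. Both
theorems apply to the uniform law on any interval around $1/2$, and to a
self-similar Cantor measure in that interval, however small its dimension.
The construction in~\cite[Example 2]{A1} takes $d$ parameters for each
chart of an atlas.
\end{example}

\begin{example}
Let $p=1$, let $\nu'$ be thick and let
$\nu=(1-\eta)\delta_{t_0}+\eta\nu'$ with $0<\eta<1$, so that $f_{t_0}$ is
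perturbed only occasionally. Every $P^n(x,\cdot)$ has an atom, hence B)
fails at all times. Theorem~\ref{T1} still applies.
\end{example}

\begin{example}\label{rot}
Nondegeneracy cannot be replaced by the validity of A) and B) for uniform
noise. Take $f_t(x)=x+t$ on $\R/\mathbb Z$ and let $\nu$ be the
middle-third Cantor measure. The convolution powers of $\nu$ are of pure
type by the Jessen--Wintner theorem, and $|\hat\nu(3^j)|$ is a nonzero
constant. So all $P^n(x,\cdot)$ are singular, and items 1 and 4 cannot both
hold.
\end{example}

\begin{example}\label{many}
For $p>d$ the product type assumption cannot simply be dropped. Fix $x$.
There is a nonempty open set of families for which $t\mapsto f_t(x)$ takes
the value $x$ at an interior point of $T$ where it is a submersion. This set
contains nondegenerate families. The normalized volume on a small piece of
the $(p-d)$-dimensional manifold $\{t:f_t(x)=x\}$ is then a thick noise
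for which $\delta_x$ is stationary.
\end{example}

\begin{remark}
Theorem~\ref{T1} covers an open and dense subset of the arcs that
generically unfold a quadratic homoclinic tangency, in any dimension. For
those arcs the conclusion holds at all points of $M$ and all noise levels.
The first tangency and recurrence assumptions of~\cite[Theorem 2]{A1} are
not needed.
\end{remark}

\section{A Tour of the Proof}\label{tour}

The aim is to show that a part of some power of $P$ gains a fraction of a
derivative in $L^2$.

\begin{enumerate}
\item[(1)] Varying one parameter in a long composition defines a vector
field. For a nondegenerate family, the brackets of these fields of any
prescribed length span the tangent space (section~\ref{families}).
\item[(2)] Let $k$ parameters vary in intervals of length $\rho$. Repeated
use of Cauchy--Schwarz replaces their average by an average of iterated
commutators. Up to an error $\rho^{k+1}$, such a commutator is the flow of
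a single bracket $Z$, for a time which is a product of $k$ independent
variables. Bourgain's theorem then gives a gain in the direction of $Z$ at
frequencies between $\rho^{-k}$ and $\rho^{-k-1}$
(section~\ref{fundamental}).
\item[(3)] Step (2) needs the noise to be spread inside intervals of length
$\rho$, and this may fail at most scales. For each frequency we find enough
good scales by letting $k$ vary (section~\ref{scales}).
\item[(4)] Together these steps give the gain of derivatives. By iteration,
a power of $P$ dominates a continuous kernel (section~\ref{smoothing}).
\item[(5)] Classical arguments on Markov chains finish the proof
(section~\ref{averages}).
\end{enumerate}

The letter $C$ denotes positive constants that may depend on $f$, on $\nu$
and on fixed data such as the length of the compositions. They never depend
on points, parameters, scales or test functions. We write $\|\cdot\|$ for
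the norm of $L^2(m)$.

\section{Velocity Fields and Their Brackets}\label{families}

\subsection{Nondegenerate Families are Open and Dense}

If $f$ is nondegenerate, compactness provides $R$ such that the jets with
$i<R$ already span $J_x$, for all $x$, $t$ and $a$. This persists under
$C^{R+1}$-small perturbations, which proves openness.

For density take $R=D+d+p$ and fix $a$. The tuple
$(j^1_x\partial_a^iY^a_t)_{0\le i<R}$ is a function of the $(R+1)$-jet of
$f$ at $(x,t)$, defined on the open set of jets with $D_xf$ invertible. In
charts,
\[
\partial_a^iY^a=(D_xf)^{-1}\partial_a^{i+1}f+
(\text{terms involving at most $i$ derivatives in $t$}).
\]
Thus, when the derivatives of lower order in $t$ are fixed,
$j^1_x\partial_a^iY^a$ is an invertible affine function of
$(\partial_a^{i+1}f,D_x\partial_a^{i+1}f)$. By this triangular structure
the map from jets to tuples is a submersion. The $D\times R$ matrices of
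rank less than $D$ form a finite union of submanifolds of codimension at
least $R-D+1>d+p$. Extend $f$ to a neighborhood of $T$. By Thom's jet
transversality theorem, the jets of an arbitrarily small perturbation of $f$
avoid the preimages of these submanifolds, for every $a$. This proves the
first assertion of Theorem~\ref{T1}.

{\em From now on $f$ is nondegenerate.}

\subsection{General Position}

A point $\ut\in T^n$ has $pn$ real coordinates $t_c$, indexed by
$c=(i,a)$ with $1\le i\le n$ and $1\le a\le p$. We call $i$ the {\em time}
of $c$. Given probabilities $\nu_1,\dots,\nu_p$ on $[0,1]$, put
$\nu_c=\nu_a$ and $\omega_n=\prod_c\nu_c$. As in discrete-time control
theory~\cite{JS}, we attach to $c$ the vector field
\[
X_c(\ut)=(Df^n_\ut)^{-1}\frac{\partial f^n_\ut}{\partial t_c}
=(f^{i-1}_\ut)^*\,Y^a_{t_i},
\]
which depends only on $t_1,\dots,t_i$. If $\SF$ is a set of coordinates in
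which at least $D$ times occur, let
\[
\kappa_\SF(x,\ut)=\min\big|j^1_xX_{c_1}(\ut)\wedge\dots\wedge
j^1_xX_{c_D}(\ut)\big|,
\]
the minimum being over $c_1,\dots,c_D\in\SF$ with distinct times. This is a
Lipschitz function.

\begin{lemma}\label{genpos}
Let $x\in M$.
\begin{enumerate}
\item For $\omega_n$-a.e.\ $\ut$, either $\kappa_\SF(x,\ut)>0$, or $t_c$ is
an atom of $\nu_c$ for some $c\in\SF$.
\item If the $\nu_a$ are Frostman, there are $C,\eta>0$ independent of $x$
such that $\omega_n\{\kappa_\SF(x,\cdot)<b\}\le Cb^\eta$ for all $b>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in M$ and let $\xi$ be a unit linear form on $J_y$. Regard
$\phi=\xi(j^1_yY^a_t)$ as a function of the $a$th coordinate of $t$, the
others being fixed. These functions are uniformly bounded in $C^R$ and
satisfy $\max_{i<R}|\phi^{(i)}|\ge1/C$ everywhere, for some $R$. So $[0,1]$
splits into boundedly many intervals, on each of which a fixed derivative
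$\phi^{(i)}$, $i<R$, has modulus at least $1/(2C)$. By Rolle's theorem
$\phi$ has finitely many zeros.

Let $b$ be small. An interval with $i=0$ does not meet $\{|\phi|\le b\}$.
If an interval with $i\ge1$ contains $i+1$ points of this set at mutual
distances at least $z$, their divided difference gives
$1/(2C\,i!)\le(i+1)bz^{-i}$. Hence
\begin{equation}\label{sublevel}
\{|\phi|\le b\}\text{ is covered by $C$ intervals of length }Cb^{1/R}.
\end{equation}

Now fix $c_1,\dots,c_D$ with increasing times. The modulus of the wedge
product is $d_1\cdots d_D$, where $d_h$ is the distance from
$j^1_xX_{c_h}$ to the span $H$ of the preceding jets. Let $c_h=(i,a)$ and
fix all coordinates except $t_{c_h}$. This fixes the proper subspace $H$,
the point $y=f^{i-1}_\ut(x)$, and the linear isomorphism $J_y\to J_x$ given
by pull-back under $f^{i-1}_\ut$. The isomorphism and its inverse are
uniformly bounded. Choosing $\xi$ to vanish on the preimage of $H$, we get
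$d_h\ge|\phi(t_{c_h})|/C$.

So $d_h$ vanishes for finitely many values of $t_{c_h}$, and item 1 follows
from Fubini's theorem. If $d_1\cdots d_D<b$ then some $d_h<b^{1/D}$, and
item 2 follows from~\eqref{sublevel} in the same way.
\end{proof}

\subsection{Long Brackets Span}

For coordinates $c_1,\dots,c_k$ with strictly increasing times, put
\[
Z_{c_1\dots c_k}(\ut)=
[\cdots[[X_{c_1}(\ut),X_{c_2}(\ut)],X_{c_3}(\ut)]\cdots,X_{c_k}(\ut)] .
\]
The next lemma is the reason for working with $1$-jets.

\begin{lemma}\label{span}
Let $\SC\subset\SF$ consist of $kD$ coordinates with distinct times. If
$\kappa_\SF(x,\ut)\ge b>0$, then every smooth function $u$ satisfies
\[
|\nabla u(x)|\le Cb^{-k}\sum|Z_{c_1\dots c_k}(\ut)\,u(x)|,
\]
where the sum is over $c_1,\dots,c_k\in\SC$ with increasing times.
\end{lemma}

\begin{proof}
Split $\SC$ into $k$ consecutive groups of $D$ coordinates. The jets at $x$
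of the fields $X_c(\ut)$ in each group form a basis of $J_x$. Let
$v\in T_xM$ be a unit vector. By Cramer's rule there are linear combinations
$B_i$ of the fields in the $i$th group, with constant coefficients bounded
by $C/b$, such that
\[
B_1(x)=v,\qquad B_i(x)=0\ \text{ and }\ DB_i(x)=\mathrm{Id}\quad(2\le i\le k).
\]
For any field $X$ and $i\ge2$ we have
$[X,B_i](x)=DB_i(x)X(x)-DX(x)B_i(x)=X(x)$. Therefore
$[\cdots[B_1,B_2]\cdots,B_k](x)=v$. Expand this bracket by multilinearity
and apply it to $u$.
\end{proof}

\section{Fundamental Lemmas}\label{fundamental}

\subsection{Products of Independent Variables}

For a measure $\pi$ on $\R$, let $\pi_\delta$ be its convolution with a
fixed compactly supported smooth approximate identity at scale $\delta$,
and let $I_s(\pi)=\iint|x-y|^{-s}d\pi(x)\,d\pi(y)$. We quote the main
theorem of~\cite{OSS}, in the case of equal exponents.

\begin{theorem}[Bourgain; Orponen--de Saxc\'e--Shmerkin]\label{oss}
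Let $k\ge2$ and $s\in(0,1]$ satisfy $ks>1$. There are
$\delta_0,\epsilon_0,\tau_0\in(0,1]$ with the following property. If
$0<\delta\le\delta_0$ and $\pi_1,\dots,\pi_k$ are probabilities on $[-1,1]$
with $I_s((\pi_i)_\delta)\le\delta^{-\epsilon_0}$, then
\[
\Big|\int e^{-2\pi\mathrm i\xi h_1\cdots h_k}\,d\pi_1(h_1)\cdots d\pi_k(h_k)\Big|
\le|\xi|^{-\tau_0}\qquad\text{for }\delta^{-1}\le|\xi|\le2\delta^{-1}.
\]
\end{theorem}

\begin{lemma}\label{sumprod}
Given $0<\beta<1$ and an integer $k>1/\beta$, there are
$\epsilon=\epsilon(\beta,k)\in(0,1]$ and $C$ such that the following holds
for $0<\delta<1$. Let $h_1,\dots,h_k$ be independent variables in $[-1,1]$
with $\mathbb P(h_i\in J)\le\delta^{-\epsilon}|J|^\beta$ for all intervals of
length $|J|\ge\delta$. Then
\[
|\E\,e^{\mathrm i\zeta h_1\cdots h_k}|\le C\delta^\epsilon
\qquad\text{for }\delta^{-1/2}\le|\zeta|\le\delta^{-1}.
\]
\end{lemma}

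\begin{proof}
Take $s\in(1/k,\beta)$ and $\epsilon=\min\{\epsilon_0/4,\tau_0/2\}$. We may
assume $\delta$ small. Put
$\delta'=2\pi/|\zeta|\in[\delta,2\pi\delta^{1/2}]$. The law of $h_i$,
mollified at scale $\delta'$, gives mass at most
$C\delta^{-\epsilon}|J|^\beta$ to every interval $J$. Its $s$-energy is thus
at most $C\delta^{-\epsilon}\le(\delta')^{-\epsilon_0}$, and
Theorem~\ref{oss} applies at scale $\delta'$.
\end{proof}

\subsection{From Averages to Commutators}

The following is an operator version of the differencing of Weyl and van
der Corput.

\begin{lemma}\label{cs}
Let $U_1,U_1',\dots,U_k,U_k'$ be independent random unitary operators on a
separable Hilbert space, with $U_i'$ distributed as $U_i$. Define
\begin{equation}\label{word}
W_1=U_1^{-1}U_1',\qquad
W_i=(U_i^{-1}W_{i-1}U_i)^{-1}\,(U_i'^{\,-1}W_{i-1}U_i').
\end{equation}
Then $\E W_k$ is a nonnegative operator and, for $\|v\|\le1$,
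\[
\|(\E U_1)\cdots(\E U_k)v\|^{2^k}\le\E\langle W_kv,v\rangle .
\]
\end{lemma}

\begin{proof}
For $k=1$ we have $\E W_1=(\E U_1)^*(\E U_1)$. For $k\ge2$ let $B$ be the
average of $U_k^{-1}W_{k-1}U_k$ over $U_k$ alone. Then
$\E W_k=\E(B^*B)\ge0$. By induction the form
$Q(w)=\langle(\E W_{k-1})w,w\rangle$ is nonnegative, hence convex. Applying
the induction hypothesis to $(\E U_k)v$ we obtain
\[
\|(\E U_1)\cdots(\E U_k)v\|^{2^{k-1}}\le Q(\E\,U_kv)\le\E\,Q(U_kv)
=\E\langle Bv,v\rangle\le(\E\|Bv\|^2)^{1/2}.
\]
Squaring gives the claim.
\end{proof}

\subsection{The Gain along a Bracket}

For a finite measure $\sigma$ on $T^n$ we write
$A_\sigma u=\int u\circ f^n_\ut\,d\sigma(\ut)$. The Sobolev norms are
$\|u\|_{H^z}=\|\Lambda^zu\|$, where $\Lambda=(1+\nabla^*\nabla)^{1/2}$.
Fix $0<\beta<1$.

\begin{definition}
Let $0<r\le1/2$ and $j\ge1$. A product probability $\sigma$ on
$[0,1]^{pn}$ is an {\em $(r,j)$-box}, with {\em corner} $\us$ and set $\SC$
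of {\em active coordinates}, if
\begin{enumerate}
\item $t_c=s_c$ almost surely for $c\notin\SC$;
\item $t_c\in[s_c,s_c+r^j]\subset[0,1]$ almost surely for $c\in\SC$;
\item $\sigma\{t_c\in J\}\le r^{-3}(|J|/r^j)^\beta$ for $c\in\SC$ and all
intervals with $|J|\ge r^{2j}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{gain}
Let $k>1/\beta$ and let $j,q$ be positive integers with
\begin{equation}\label{window}
3/\epsilon(\beta,k)\le q-kj\le j-1 .
\end{equation}
Let $\sigma$ be an $(r,j)$-box with corner $\us$, whose active coordinates
$c_1,\dots,c_k$ have strictly increasing times. Put $\lambda=r^{-q}$ and
$Z=Z_{c_1\dots c_k}(\us)$. If $u$ is smooth and
\begin{equation}\label{freq}
\|u\|_{H^i}\le\lambda^i\qquad(i=0,1,2),
\end{equation}
then $\|ZA_\sigma u\|\le C\lambda\,r^{2^{-k}}$, where $C$ depends only on
$f,n,k,\beta$.
\end{lemma}

\begin{proof}
Write $\rho=r^j$, $X_i=X_{c_i}(\us)$ and $\tau_i=t_{c_i}-s_{c_i}\in[0,\rho]$.

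\smallskip
{\em Step 1: reduction to unitary operators.}
Let $\mathbf e_c$ be the coordinate vectors and set
$g^i_\tau=(f^n_\us)^{-1}\circ f^n_{\us+\tau\mathbf e_{c_i}}$. This is a
smooth curve of diffeomorphisms that leaves the identity with velocity
$X_i$. In its definition the maps applied after the time of $c_i$ cancel.
Since the times increase, it follows that
\[
f^n_\ut=f^n_\us\circ g,\qquad g=g^k_{\tau_k}\circ\dots\circ g^1_{\tau_1}.
\]
For a diffeomorphism $\psi$ let $U_\psi v=|\det D\psi|^{1/2}\,v\circ\psi$, a
unitary operator of $L^2(m)$. With $U_i=U_{g^i_{\tau_i}}$ we have
$U_g=U_1\cdots U_k$, and the $U_i$ are independent.

Put $u_0=u\circ f^n_\us$, so that $\|u_0\|_{H^i}\le C\lambda^i$ for
$i\le2$, and put $\tilde Z=Z+\frac12\operatorname{div}Z$. The map $g$ is
$C\rho$-close to the identity in $C^1$, and
$Z(u_0\circ g)=((g_*Z)u_0)\circ g$. Hence
\[
\|Z(u_0\circ g)-U_g\tilde Zu_0\|\le C(\rho\lambda+1)\le C\lambda r .
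\]
Choose the constant $C_1$ so that $v=\tilde Zu_0/(C_1\lambda)$ has
$\|v\|\le1$. Then $\|v\|_{H^1}\le C\lambda$. Let $\tau_i'$ be independent
copies of the $\tau_i$. Lemma~\ref{cs} gives
\begin{equation}\label{step1}
\|ZA_\sigma u\|\le C\lambda\big(r+(\E\langle W_kv,v\rangle)^{2^{-k}}\big).
\end{equation}

{\em Step 2: the commutator is almost a flow.}
We have $W_i=U_{w_i}$, where $w_i$ is a word in the maps $g^h_{\tau_h}$,
$g^h_{\tau'_h}$ and depends smoothly on $\us$, $\tau$ and $\tau'$. The
operators $K_i:\varphi\mapsto\varphi\circ w_i$ obey the same
recursion~\eqref{word}, with plain composition operators in place of the
unitary ones. Expand them as formal Taylor series in $(\tau,\tau')$, with
differential operators as coefficients, and write $O(i)$ for terms of degree
at least $i$. We claim that
\[
K_i=1+H_iZ_i+O(i+1),\qquad
H_i=\prod_{h\le i}(\tau_h'-\tau_h),\quad Z_i=Z_{c_1\dots c_i}(\us).
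\]
This is clear for $i=1$. Assume it for $i$, and let
$F=1+\tau_{i+1}X_{i+1}+O(2)$ be composition with $g^{i+1}_{\tau_{i+1}}$.
Then
\[
S:=F^{-1}K_iF=K_i+F^{-1}[K_i-1,F-1]=K_i+H_i\tau_{i+1}Z_{i+1}+O(i+2).
\]
Define $S'$ likewise with $\tau'_{i+1}$. Then
$K_{i+1}=S^{-1}S'=1+S^{-1}(S'-S)$ has the required form.

Let $\phi_h$ be the flow of $Z$ and let $H=H_k$. Apply the claim to the
components of an embedding of $M$ in Euclidean space. It shows that $w_k$
and $\phi_H$ have the same Taylor polynomial of degree $k$ in
$(\tau,\tau')$. So their $C^1$ distance is at most $C\rho^{k+1}$, uniformly
in $\us$.

If $\psi$ is at $C^1$ distance $y$ from the identity, then
$\|U_\psi v'-v'\|\le Cy\|v'\|_{H^1}$ for all $v'$. For small $y$ this follows
by integrating along the geodesics from $x$ to $\psi(x)$, and otherwise it is
trivial. Therefore, by the upper bound in~\eqref{window},
\begin{equation}\label{step2}
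\|W_kv-U_{\phi_H}v\|\le C\rho^{k+1}\lambda=Cr^{(k+1)j-q}\le Cr .
\end{equation}

{\em Step 3: averaging along the flow.}
The generator of the unitary group $U_{\phi_h}$ agrees with $\tilde Z$ on
smooth functions. Let $\varsigma$ be the spectral measure of $u_0$, so that
$\langle U_{\phi_h}u_0,u_0\rangle=\int e^{\mathrm ih\zeta}d\varsigma(\zeta)$.
Then $\int\zeta^{2i}d\varsigma=\|\tilde Z^iu_0\|^2\le C\lambda^{2i}$ for
$i=0,1,2$, and
\[
\E\langle U_{\phi_H}v,v\rangle=\frac1{C_1^2\lambda^2}
\int\zeta^2\;\E\,e^{\mathrm iH\zeta}\,d\varsigma(\zeta).
\]
The regions $|\zeta|<r\lambda$ and $|\zeta|>\lambda/r$ each contribute at
most $Cr^2$, by the moment bounds with $i=0$ and $i=2$ respectively.

For the remaining region put $\delta=r^{q-kj+1}$ and
$\epsilon=\epsilon(\beta,k)$. By~\eqref{window} we have
$r^j\le\delta\le r^4$ and $\delta^\epsilon\le r^3$. The variables
$h_i=(\tau_i'-\tau_i)/\rho$ are independent and lie in $[-1,1]$.
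Conditioning on $\tau_i$, we get from the definition of a box
\[
\mathbb P(h_i\in J)\le r^{-3}|J|^\beta\le\delta^{-\epsilon}|J|^\beta
\qquad\text{if }|J|\ge\delta .
\]
Moreover $H\zeta=\rho^k\zeta\,h_1\cdots h_k$, and in this region
$\delta^{-1/2}\le r^2\delta^{-1}\le\rho^k|\zeta|\le\delta^{-1}$.
Lemma~\ref{sumprod} gives $|\E\,e^{\mathrm iH\zeta}|\le Cr^3$. Hence
$|\E\langle U_{\phi_H}v,v\rangle|\le Cr^2$. Together with~\eqref{step2}
and~\eqref{step1} this proves the lemma.
\end{proof}

\section{Decomposition of the Noise}\label{scales}

Let $I_\ell(\tau)$ be the dyadic interval of length $2^{-\ell}$ containing
$\tau\in[0,1]$. These intervals are half-open, except for the last one.

\begin{definition}
Let $\SF_0$ be a set of coordinates of $T^N$, let $0<\alpha\le1$ and let
$\ell_0\ge1$. A Borel set $E\subset T^N$ is
{\em $(\SF_0,\alpha,\ell_0)$-diffuse} if for each $\ut\in E$ and each
$\ell\ge\ell_0$ there is $c\in\SF_0$ with
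$\nu_c(I_\ell(t_c))\le2^{-\alpha\ell}$.
\end{definition}

\begin{lemma}\label{diffuse}
Let $\nu\ll\nu_1\times\dots\times\nu_p$ be thick. There are $N$ and an
$(\SF_0,\alpha,\ell_0)$-diffuse set $E\subset T^N$ such that
$\omega_N(E)>0$, $\omega_N|_E\le C\nu^N$, and $t_c$ is not an atom of $\nu_c$
whenever $\ut\in E$ and $c\in\SF_0$.
\end{lemma}

\begin{proof}
Let $N$ be given by thickness and let $Q_\ell(\ut)=\prod_cI_\ell(t_c)$. Let
$S$ be the set where
$\liminf_\ell\,-\ell^{-1}\log_2\omega_N(Q_\ell(\ut))=0$. For every $y>0$,
each point of $S$ lies for infinitely many $\ell$ in a dyadic cube of side
$2^{-\ell}$ and mass at least $2^{-y\ell}$. There are at most $2^{y\ell}$
such cubes, so $\dim_HS\le y$. Thus $\dim_HS=0$ and
$\nu^N(T^N\setminus S)>0$.

Since $\nu^N\ll\omega_N$, countable additivity yields $\SF_0,\alpha,\ell_0$
and a set $E$ with $\omega_N(E)>0$ on which:
\begin{itemize}
\item $d\nu^N/d\omega_N$ is bounded away from zero;
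\item $\omega_N(Q_\ell(\ut))\le2^{-pN\alpha\ell}$ for all $\ell\ge\ell_0$;
\item $\nu_c\{t_c\}=0$ for $c\in\SF_0$, and
$\nu_c\{t_c\}>2^{-\alpha\ell_0}$ for $c\notin\SF_0$.
\end{itemize}
By the second property one of the $pN$ factors $\nu_c(I_\ell(t_c))$ is at
most $2^{-\alpha\ell}$. By the third, its index belongs to $\SF_0$.
\end{proof}

Given $\alpha$, we now fix constants in the following order:
\[
\beta=\frac\alpha4,\qquad k_0=\Big\lfloor\frac1\beta\Big\rfloor+1,\qquad
k_1=\Big\lfloor\frac{2k_0}\beta\Big\rfloor,\qquad
q_0=\max_{k_0\le k\le k_1}\Big\lceil\frac3{\epsilon(\beta,k)}\Big\rceil,
\]
then an integer $K$ with $\beta K/2>k_1q_0+1$, and finally $q=k_0K$.

Call $j\in\{1,\dots,K-1\}$ {\em admissible} if $k=\lfloor q/j\rfloor$
satisfies $k_0\le k\le k_1$ and $q-kj\ge q_0$. In that case~\eqref{window}
holds. If $\beta K/2\le j<K$ then $k_0\le k\le k_1$, and for each $k$ at most
$q_0$ integers $j$ satisfy $0\le q-kj<q_0$. Hence the number of
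non-admissible $j\in\{0,\dots,K-1\}$ is at most
\begin{equation}\label{count}
\beta K/2+1+k_1q_0<\beta K .
\end{equation}

\begin{lemma}\label{decomp}
Let $E\subset T^N$ be $(\SF_0,\alpha,\ell_0)$-diffuse and let
$\theta\le\omega_N|_E$ be a measure. For $r=2^{-\ell}$, $\ell\ge\ell_0$, we
can write
\[
\theta=\theta'+\int\sigma\,d\Pi(\sigma)
\]
with positive measures $\theta'$ and $\Pi$ of masses at most $Cr$ and $1$.
Each $\sigma$ is an $(r,j)$-box for some admissible $j$, and has a single
active coordinate, which lies in $\SF_0$.
\end{lemma}

\begin{proof}
Ignore the null set where some $\nu_c(I_i(t_c))$ vanishes. Put into
$\theta'$ the points $\ut$ such that
\[
\nu_c(I_{(j+1)\ell}(t_c))<r^2\,\nu_c(I_{j\ell}(t_c))
\qquad\text{for some $c$ and some }0\le j<K .
\]
A dyadic interval of length $r^j$ contains $1/r$ dyadic intervals of length
$r^{j+1}$, so these points have mass at most $pNKr$.

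Say that $\tau\in[0,1]$ is {\em $(c,j)$-regular} if
\begin{equation}\label{regular}
\nu_c(I_{j'\ell}(\tau))\le r^{\beta(j'-j)}\,\nu_c(I_{j\ell}(\tau))
\qquad\text{for }j\le j'\le2K .
\end{equation}
We claim that each remaining $\ut\in E$ has a coordinate $c\in\SF_0$ such
that $t_c$ is $(c,j)$-regular for some admissible $j$. The argument is that
of Pliss' lemma~\cite{Pl}. Choose $c\in\SF_0$ with
$\nu_c(I_{K\ell}(t_c))\le r^{\alpha K}$ and set
\[
\psi(j)=\frac{\log\nu_c(I_{j\ell}(t_c))}{\log r}-\beta j,\qquad
\psi_*(j)=\min_{j\le j'\le2K}\psi(j').
\]
Then $\psi_*(0)\le0$ and $\psi_*(K)\ge\alpha K-2\beta K=2\beta K$. Suppose
$j<K$ and $\psi_*(j+1)>\psi_*(j)$. Then $\psi_*(j)=\psi(j)$, which means that
$t_c$ is $(c,j)$-regular, and
\[
\psi_*(j+1)-\psi_*(j)\le\psi(j+1)-\psi(j)\le2 .
\]
So $t_c$ is $(c,j)$-regular for at least $\beta K$ values $j<K$.
By~\eqref{count} one of them is admissible.

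Partition the remaining points into Borel sets $E_{c,j}$ accordingly. On
$E_{c,j}$, fix the coordinates other than $t_c$ and the dyadic interval $I$
of length $r^j$ containing $t_c$. By Fubini's theorem $\theta|_{E_{c,j}}$ is
an average, over the fixed coordinates, of a sum over $I$ of measures
$\theta_I\le\nu_c|_I$ carried by $(c,j)$-regular points. Put into $\theta'$
those $\theta_I$ of mass less than $r\nu_c(I)$. This costs at most $r$ for
each pair $(c,j)$.

Normalize any other nonzero $\theta_I$. By~\eqref{regular}, the resulting
probability gives mass at most $r^{-1}r^{\beta(j'-j)}$ to each dyadic
interval of length $r^{j'}$, $j\le j'\le2j$. An interval $J$ with
$r^{j'+1}<|J|\le r^{j'}$ meets at most two of these. Its mass is thus at most
$2r^{-2}(|J|/r^j)^\beta\le r^{-3}(|J|/r^j)^\beta$. For $|J|>r^j$ this bound is
trivial. So we have obtained an $(r,j)$-box. The mass of $\Pi$ is at most
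that of $\theta$.
\end{proof}

\section{Singular Noise is Smoothing}\label{smoothing}

Keep a diffuse set $E\subset T^N$ and the constants of the previous section.
Let
\[
L=Kk_1D,\qquad n=NL,
\]
and view $T^n$ as a product of $L$ blocks $T^N$. Let $\SF$ be the union of
the copies of $\SF_0$ in the blocks, and write $\kappa=\kappa_\SF$.

\begin{proposition}\label{smooth}
Let $\Theta=\theta_1\times\dots\times\theta_L$ with
$\theta_i\le\omega_N|_E$, and let $\chi\in C^\infty(M)$. Suppose that for
some $C,\eta>0$
\begin{equation}\label{small}
\Theta\{\kappa(x,\cdot)<b\}\le Cb^\eta
\qquad\text{for all }x\in\supp\chi\text{ and }b>0 .
\end{equation}
Then there is $\vartheta>0$ such that $u\mapsto\chi A_\Theta u$ is bounded
from $H^{z-\vartheta}$ to $H^z$ for every $z\in\R$.
\end{proposition}

\begin{proof}
Let $r=2^{-\ell}$ with $\ell\ge\ell_0$, let $\lambda=r^{-q}$, and let $u$ be
a smooth function satisfying~\eqref{freq}.

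Apply Lemma~\ref{decomp} to each $\theta_i$. In a product of $L$ boxes, one
from each block, at least $k_1D$ factors share the same $j$. Keep $kD$ of
them, where $k=\lfloor q/j\rfloor$, and write all the other factors as
averages of Dirac masses. We obtain
\[
\Theta=\Theta'+\int\sigma\,d\Pi(\sigma),
\]
where $\Theta'$ has mass at most $Cr$ and $\Pi$ has mass at most $1$. Each
$\sigma$ is now an $(r,j)$-box, with $j$ admissible, having $kD$ active
coordinates that lie in $\SF$ and have distinct times. Let $\us(\sigma)$ be
its corner, and let $\mathcal Z(\sigma)$ be the list of brackets
$Z_{c_1\dots c_k}(\us(\sigma))$ formed with its active coordinates.

Fix one such bracket $Z$ and condition on the active coordinates not
involved in it. The result is a box as in Lemma~\ref{gain}. Its corner has
moved by at most $Cr$, which changes the bracket by at most $Cr$ in the
uniform norm. Since $\|\nabla(u\circ f^n_\ut)\|\le C\lambda$ for all $\ut$,
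averaging back gives
\begin{equation}\label{boxgain}
\|ZA_\sigma u\|\le C\lambda r^\gamma
\qquad\text{for }Z\in\mathcal Z(\sigma),\quad\text{where }\gamma=2^{-k_1}.
\end{equation}

Put $b=r^{\gamma/(2k_1)}\ge r$ and let $x\in\supp\chi$. If
$\kappa(x,\us(\sigma))<b$, then $\sigma$ is carried by
$\{\kappa(x,\cdot)<Cb\}$, because $\kappa$ is Lipschitz. By~\eqref{small}
such boxes have $\Pi$-measure at most $Cb^\eta$. We use Cauchy--Schwarz for
them and Lemma~\ref{span} for the others:
\begin{align*}
|\nabla A_\Theta u(x)|\le{}&|\nabla A_{\Theta'}u(x)|
+Cb^{\eta/2}\Big(\int|\nabla A_\sigma u(x)|^2\,d\Pi(\sigma)\Big)^{1/2}\\
&+Cb^{-k_1}\int\sum_{Z\in\mathcal Z(\sigma)}|ZA_\sigma u(x)|\,d\Pi(\sigma).
\end{align*}
By~\eqref{boxgain} the $L^2$ norm of the right hand side is at most
$C\lambda(r+b^{\eta/2}+r^{\gamma/2})$. Since $r=\lambda^{-1/q}$ and
$\|A_\Theta u\|\le C$, there is $\vartheta>0$, independent of $\ell$, with
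\begin{equation}\label{H1}
\|\chi A_\Theta u\|_{H^1}\le C\lambda^{1-4\vartheta}.
\end{equation}
After enlarging $C$ this also holds for $1\le\ell<\ell_0$.

Now let $u$ be any smooth function. Write $u=\sum_{\ell\ge1}u_\ell$, where
$u_\ell$ is the spectral projection of $u$ to
$2^{q(\ell-1)}\le\Lambda<\lambda_\ell:=2^{q\ell}$. When $u_\ell\ne0$, the
function $u_\ell/\|u_\ell\|$ satisfies~\eqref{freq} with
$\lambda=\lambda_\ell$. The operator $\chi A_\Theta$ is bounded on every
Sobolev space, since it averages compositions with a compact smooth family of
diffeomorphisms. Using~\eqref{H1} and
$\|w\|_{H^z}^2\le\|w\|_{H^1}\|w\|_{H^{2z-1}}$, we get
\[
\|\chi A_\Theta u_\ell\|_{H^z}\le C_z\lambda_\ell^{z-2\vartheta}\|u_\ell\|
\le C_z'\lambda_\ell^{-\vartheta}\|u\|_{H^{z-\vartheta}} .
\]
Summing over $\ell$ concludes the proof.
\end{proof}

We recall a consequence of the Sobolev embedding. If $z>d/2+k$, the map
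$y\mapsto\delta_y\in H^{-z}$ is of class $C^k$. So a bounded operator
$Q:H^{-z}\to H^z$ has the $C^k$ kernel
$G(x,y)=\langle\delta_x,Q\delta_y\rangle$ with respect to $m$.

\begin{proposition}\label{minor}
Let $\nu$ be thick and of product type. There are $n_0\ge1$ and a continuous
function $G\ge0$ on $M\times M$ such that
\[
P^{n_0}(x,dy)\ge G(x,y)\,dm(y)\quad\text{for all }x,
\qquad\inf_x\int G(x,y)\,dm(y)>0 .
\]
\end{proposition}

\begin{proof}
Take $E$ from Lemma~\ref{diffuse} and let $x\in M$. By
Lemma~\ref{genpos}(1), $\kappa(x,\cdot)>0$ almost everywhere for
$(\omega_N|_E)^L$, hence at some point of the support of this measure.
Choose a neighborhood $B_1\times\dots\times B_L$ of that point and a
neighborhood $O$ of $x$ such that $\kappa$ is bounded away from zero on
$O\times B_1\times\dots\times B_L$. Then
$\Theta=\prod_i\omega_N|_{E\cap B_i}$ is nonzero, is at most $C\nu^n$, and
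satisfies~\eqref{small} whenever $\supp\chi\subset O$.

Cover $M$ by finitely many such sets $O$, with measures $\Theta_h$ and a
subordinate smooth partition of unity $\chi_h$. For a small constant
$a>0$, the operator $Q=a\sum_h\chi_hA_{\Theta_h}$ satisfies
\[
0\le Qu\le P^nu\quad\text{for }u\ge0,\qquad\inf Q1>0 .
\]
By Proposition~\ref{smooth} some power $Q^i$ maps $H^{-d}$ boundedly to
$H^d$. Its kernel $G$ is continuous and has the required properties with
$n_0=ni$.
\end{proof}

\section{Time Averages and Minimal Sets}\label{averages}

The passage from Proposition~\ref{minor} to Theorem~\ref{T1} follows
classical lines; compare~\cite{Do,MT,A1}. In the first three subsections
$\nu$ is thick and of product type. We use two known theorems.

\begin{itemize}
\item {\em Breiman}~\cite{Br}. Suppose a Markov operator on a compact metric
space preserves continuous functions and has a unique stationary
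probability. Then, from every starting point, the time averages of each
continuous function converge almost surely to its integral.
\item {\em Doeblin}~\cite[Chapter V, \S5]{Do}. Suppose there are $n_0$ and
$\varepsilon>0$ such that $P^{n_0}(x,B)\le1-\varepsilon$ for all $x$ whenever
$m(B)\le\varepsilon$. Then, for some $n_*\ge1$, the measures
$P^{nn_*}(x,\cdot)$ converge in total variation, exponentially fast and
uniformly in $x$.
\end{itemize}

\subsection{Finitely Many Minimal Sets}

By Proposition~\ref{minor} and uniform continuity there are $\xi,a>0$ and,
for each $x\in M$, an open ball $B_x$ of radius $\xi$ such that
\begin{equation}\label{ball}
P^{n_0}(x',\cdot)\ge a\,m|_{B_x}\qquad\text{for all }x'\in B(x,\xi).
\end{equation}

Following~\cite{A1}, call a set {\em c-invariant} if every $f_t$ with
$t\in\supp\nu$ maps it into itself. A {\em minimal set} is a minimal nonempty
closed c-invariant set. Every nonempty closed c-invariant set contains one,
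and distinct minimal sets are disjoint. By~\eqref{ball}, a closed c-invariant
set containing $x$ contains $B_x$. So there are only finitely many minimal
sets $\SM_1,\dots,\SM_l$. Their interiors $O_1,\dots,O_l$ are nonempty, and
are c-invariant because the $f_t$ are open maps.

\begin{lemma}\label{reach}
Let $F$ be nonempty, closed and c-invariant, and let $W$ be an open set that
meets every minimal set contained in $F$. There is $n_1$ such that
$\inf_{x\in F}\sum_{j=0}^{n_1}P^j(x,W)>0$.
\end{lemma}

\begin{proof}
For $x\in F$, the closure of $\{f^j_\ut(x):j\ge0,\ \ut\in\Delta\}$ is
c-invariant. It therefore contains a minimal set and meets $W$. Nonempty open
subsets of $\Delta$ have positive measure, so $P^j(x,W)>0$ for some $j$. The
functions $P^j(\cdot,W)$ are lower semicontinuous and $F$ is compact.
\end{proof}

Apply the lemma to $F=M$ and $W=O:=O_1\cup\dots\cup O_l$. Since $O$ is
c-invariant, $\inf_xP^{n_1}(x,O)>0$, and the Markov property gives
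\begin{equation}\label{absorb}
P^n(x,M\setminus O)\le Ce^{-n/C}\qquad\text{for all }x\text{ and }n .
\end{equation}

\subsection{The Physical Probabilities}

Fix $i$ and $y\in\SM_i$, and apply Lemma~\ref{reach} to $F=\SM_i$ and
$W=B(y,\xi)$. Every stationary probability $\mu$ on $\SM_i$ then has
$\mu(W)>0$, and $\mu\ge a\mu(W)\,m|_{B_y}$ by~\eqref{ball}. No two such
measures are mutually singular. Hence $\SM_i$ carries exactly one stationary
probability $\mu_i$, and it is ergodic. Its support is closed and
c-invariant, so it equals $\SM_i$. This gives item 2.

The absolutely continuous part $\mu'$ of $\mu_i$ is nonzero. The measure
$\mu'P\le\mu_i$ is absolutely continuous, so $\mu'P\le\mu'$, and equality
holds because the masses agree. By uniqueness $\mu_i=\mu'$.

By Breiman's theorem and the separability of $C^0(M)$, the basin of $\mu_i$
contains $\SM_i$, so $\mu_i$ is physical. By~\eqref{absorb}, any stationary
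probability is carried by the disjoint c-invariant sets $\SM_i$. Its
restriction to $\SM_i$ is then stationary, hence a multiple of $\mu_i$. This
gives item 1.

\subsection{Time Averages and Rate of Convergence}

Define
\[
V_i(x)=\{\ut\in\Delta:f^n_\ut(x)\in O_i\text{ for some }n\ge0\}.
\]
These sets are open and pairwise disjoint, and 3(a) follows
from~\eqref{absorb}. Item 3(b) follows from the Markov property at the time
of entry into $O_i$, since $O_i$ lies in the basin of $\mu_i$. If
$\ut\in V_j(x)$ then $\ut\in V_j(y)$ for all $y$ near $x$. So
$1_{V_i(y)}\to1_{V_i(x)}$ on a set of full measure as $y\to x$, and dominated
convergence gives 3(c).

By~\eqref{ball} we have $P^{n_0}(x,B)\le1-a\,m(B_x\setminus B)$, so Doeblin's
theorem applies. Let $\pi_x=\lim_nP^{nn_*}(x,\cdot)$. Then
$\pi_xP^{n_*}=\pi_x$. The averages in item 4 therefore converge,
exponentially and uniformly in $x$, to the stationary probability
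$n_*^{-1}\sum_{0\le j<n_*}\pi_xP^j$. By~\eqref{absorb}, its mass on $\SM_i$
is $\lim_nP^n(x,O_i)=\nu^\infty(V_i(x))$. Together with item 1 this gives
item 4.

\subsection{Thickness is Necessary}

Suppose $\nu$ is not thick. For each $n$ the measure $\nu^n$ is carried by a
set of Hausdorff dimension zero. Its image under the Lipschitz map
$\ut\mapsto f^n_\ut(x)$ has zero volume. So every $P^n(x,\cdot)$ is singular,
and items 1 and 4 cannot both hold. The proof of Theorem~\ref{T1} is
complete.

\subsection{Smooth Densities}

Let $\nu$ be as in Theorem~\ref{T2}. It is thick and of product type. Take
$N=1$, $E=T$, let $\SF_0$ contain all coordinates, and let $\alpha$ be smaller
than all the Frostman exponents. Then $E$ is diffuse for large $\ell_0$. Take
$\theta_i=\nu/C$ and $\chi=1$. Condition~\eqref{small} holds by
Lemma~\ref{genpos}(2), and $A_\Theta$ is a positive multiple of $P^n$.

By Proposition~\ref{smooth}, for every $z$ some power of $P$ maps $H^{-z}$
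boundedly to $H^z$. Taking $z>d/2+k$ gives a $C^k$ kernel $G$. By
stationarity $\mu_i$ has the $C^k$ density $\int G(x,\cdot)\,d\mu_i(x)$. The
function $u_i(x)=\nu^\infty(V_i(x))=\lim_nP^n(x,O_i)$ satisfies $Pu_i=u_i$, so
$u_i=\int G(\cdot,y)u_i(y)\,dm(y)$ is also $C^k$. As $k$ is arbitrary,
Theorem~\ref{T2} follows.

\section{Some Questions}\label{questions}

\begin{enumerate}
\item[(1)] Thickness is necessary for items 1 and 4 together. We have not
shown that it is necessary for finiteness alone. Does a generic arc have
finitely many ergodic stationary probabilities under every noise without
atoms?
\item[(2)] Example~\ref{many} needs $p>d$. Can the product type assumption be
removed for generic families when $2\le p\le d$?
\item[(3)] The number of derivatives used in the proof grows as the dimension
of the noise decreases. Is there a finite degree of smoothness that serves
for all thick noises?
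\item[(4)] The length of the brackets also depends on the noise. How many
steps are really needed before a Frostman noise of exponent $\alpha$ produces
a transition density?
\end{enumerate}

\end{document}
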